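# Edge universality for Bergman kernels in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling limit of weighted polynomial Bergman kernels, and of full and partial Bergman kernels on projective manifolds, at the edge of the equilibrium set. For a $C^2$ weight that is strictly plurisubharmonic at a point $p$, the limit at $p$ is the error-function kernel if and only if the equilibrium set has a tangent half-space at $p$. For $C^3$ weights this holds at almost every point of the measure-theoretic edge. No symmetry or analyticity is assumed. The main step is a Liouville theorem for the complex Monge–Ampère obstacle problem, proved by a three-lines argument that uses a barrier of Chen, Feldman and Hu.

## 1. Introduction

### 1.1 Setting

We treat two settings together, in complex dimension $n\ge1$. In each, $H_k$ is a Hilbert space with norm $\|s\|^2=\int_X|s|^2e^{-k\varphi}dV$, and certain plurisubharmonic (psh) weights are called *admissible*.

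**(P) Polynomials.** Here $X=X^\circ=\mathbb C^n$, $dV$ is Lebesgue measure $dm$, and $\varphi\in C^2$ satisfies $\liminf_{\xi\to\infty}\varphi/\log|\xi|^2>1$. For large $k$, $H_k$ is the space of polynomials of degree $<k$. A psh function $\psi$ is admissible if $\psi\le\log(1+|\xi|^2)+O(1)$.

**(L) Line bundles.** Here $X$ is a projective manifold, $dV$ is a smooth volume form, and $L$ is a line bundle with a $C^2$ metric $e^{-\varphi}$. Fix $\lambda>0$ and a nonzero coherent ideal sheaf $\mathfrak a$. Write $|\mathfrak a|^2=\sum|a_j|^2$ for local generators $a_j$, and put
$$H_k=\{s\in H^0(X,L^k):|s|=O(|\mathfrak a|^{\lambda k})\}.$$
A psh weight $\psi$ on $L$ is admissible if $\psi\le\lambda\log|\mathfrak a|^2+O(1)$.

Let $\mu:\tilde X\to X$ be a log resolution, an isomorphism away from the zeros of $\mathfrak a$, with $\mathfrak a\mathcal O_{\tilde X}=\mathcal O(-E)$. We assume that $\alpha=\mu^*c_1(L)-\lambda[E]$ is big. Let $X^\circ$ be the Zariski open set $\mu(\mathrm{Amp}(\alpha)\setminus E)$, where Amp denotes the ample locus. The choice $\mathfrak a=\mathcal O_X$ gives all sections. The ideal of a submanifold $Y$ gives the sections vanishing to order at least $\lambda k$ along $Y$.

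In both settings let $K_k(q,q')=\sum s_j(q)\overline{s_j(q')}$, where $(s_j)$ is an orthonormal basis of $H_k$. Put
$$u=\sup\{\psi\text{ admissible}:\psi\le\varphi\},\qquad D=\{u=\varphi\},\qquad \Omega=X^\circ\cap\{dd^c\varphi>0\}.$$
In local coordinates write $dV=J\,dm$. Where $dd^c\varphi>0$, the normalized density is
$$N_k(q)=\frac{\pi^nJ(q)K_k(q,q)e^{-k\varphi(q)}}{k^n\det\varphi_{i\bar j}(q)}.$$

### 1.2 Previous results

Berman showed that the Bergman measures concentrate on $D$ [B1], and proved universality of the kernel in the bulk [B2]. He left the edge as an open problem in [B2]. The best results since then are the following.

- **Dimension one.** Hedenmalm and Wennman [HW] proved the error-function law at a regular edge consisting of one Jordan curve. Cronvall and Wennman [CW] allowed several components. Both assume real-analyticity.
- **Polynomials, $n\ge2$.** Molag [M] proved the law for radial weights and for sums of suitable planar weights. He conjectured it for strictly psh $C^2$ weights with smoothly bounded droplet [M, Conjectures 1 and 2].
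- **Vanishing along a divisor.** Ross and Singer [RS] proved the law for small $\lambda$ when the data are invariant under a holomorphic circle action near the divisor. Zelditch and Zhou treated general circle actions [ZZ1] and spectral subspaces of Toeplitz operators [ZZ2]. Both papers record the divisor problem without symmetry as unsolved.

### 1.3 New results

Fix $p\in\Omega$, a frame of $L$, and *adapted coordinates*: holomorphic coordinates $\xi$ with $\varphi_{i\bar j}(p)=\delta_{ij}$. For $q$ near $p$, let $P_q$ be a holomorphic quadratic polynomial with
$$\varphi(q+\xi)=2\operatorname{Re}P_q(\xi)+\sum\varphi_{i\bar j}(q)\xi_i\bar\xi_j+o(|\xi|^2).$$
Define
$$T_{k,q}s(\zeta)=\Big(\frac{\pi^nJ(p)}{k^n}\Big)^{1/2}s\Big(q+\frac{\zeta}{\sqrt k}\Big)e^{-kP_q(\zeta/\sqrt k)},\qquad 
\mathcal K_{k,q}(\zeta,\eta)=\sum_jT_{k,q}s_j(\zeta)\overline{T_{k,q}s_j(\eta)}.$$
As $k\to\infty$ and $q\to p$, locally uniformly in $\zeta$,
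$$N_k(q+\zeta/\sqrt k)=(1+o(1))\,\mathcal K_{k,q}(\zeta,\zeta)e^{-|\zeta|^2}.\tag{1}$$

Write $\zeta=(z,w)$ and $\eta=(z',w')$ in $\mathbb C\times\mathbb C^{n-1}$, with $z=x+iy$. Put
$$\mathbb H=\{x\le0\},\qquad \mathcal K_{\mathbb H}(\zeta,\eta)=\tfrac12e^{\langle\zeta,\eta\rangle}\operatorname{erfc}\Big(\frac{z+\bar z'}{\sqrt2}\Big),\qquad D_{q,r}=\frac{D-q}{r}.$$
Convergence of sets always means $L^1_{\rm loc}$ convergence of their indicator functions.

**Theorem A.** *In either setting, for $p\in\Omega$ and adapted coordinates, the following are equivalent.*

1. *$D_{p,r}\to\mathbb H$ as $r\to0$.*
2. *$\mathcal K_{k,p}\to\mathcal K_{\mathbb H}$ locally uniformly on $\mathbb C^n\times\mathbb C^n$.*
3. *$N_k(p+\zeta/\sqrt k)\to\frac12\operatorname{erfc}(\sqrt2\,x)$ locally uniformly.*

Any tangent half-space can be rotated to $\mathbb H$ by a unitary change of coordinates. The next theorem assumes nothing about the edge.

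**Theorem B.** *If $\varphi$ is $C^3$ on $\Omega$, then $D$ has locally finite perimeter in $\Omega$. Consequently, the statements of Theorem A hold, in suitable adapted coordinates, at $\mathcal H^{2n-1}$-almost every point of $\Omega$ at which $D$ has neither density $0$ nor density $1$.*

In particular, this covers partial Bergman kernels for every $\lambda$ for which $\alpha$ is big.

**Corollary C (Molag's conjectures).** *In setting (P), suppose that the droplet $S=\operatorname{supp}(dd^cu)^n$ is a domain with $C^1$ boundary near $p\in\partial S\cap\Omega$, with outer unit normal $\mathbf n$ at $p$. Let $\langle Hv,v\rangle$ be the Levi form of $\varphi$ at $p$, and put*
$$\nu=\frac{H^{-1/2}\mathbf n}{|H^{-1/2}\mathbf n|},\qquad q=p+(kH)^{-1/2}\zeta,\qquad q'=p+(kH)^{-1/2}\eta.$$
*Then, locally uniformly and up to unimodular factors $c_k(\zeta)\overline{c_k(\eta)}$,*
$$\frac{\pi^nK_k(q,q')e^{-k(\varphi(q)+\varphi(q'))/2}}{k^n\det H}\longrightarrow
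\frac12e^{\langle\zeta,\eta\rangle-(|\zeta|^2+|\eta|^2)/2}\operatorname{erfc}\Big(\frac{\langle\zeta,\nu\rangle+\langle\nu,\eta\rangle}{\sqrt2}\Big).$$

Restricting to the line $\mathbb C\nu$ gives Conjecture 1 of [M]. Rotating $\nu$ to $(1,\dots,1)/\sqrt n$ gives Conjecture 2. As printed, the first conjecture has $\mathbf n$ in place of $\nu$, and the second scales by $\det H$ in place of $H$. The formula above gives the correct normalization for general $H$.

**Corollary D (the Ross–Singer law without symmetry).** *Let $\varphi$ be smooth with $dd^c\varphi>0$ on $X$, and let $\mathfrak a$ be the ideal of a submanifold $Y$. For all sufficiently small $\lambda>0$,*
$$\sup_X\Big|N_k-\tfrac12\operatorname{erfc}\big(\sqrt{2k}\,d\big)\Big|\to0.$$
*Here $d$ is the signed distance to $\partial D$ in the metric $\sum\varphi_{i\bar j}d\xi_id\bar\xi_j$, taken positive outside $D$.*

Even for $n=1$, Theorem A removes the analyticity assumed in [HW, CW]. Our results concern the leading term. They do not give the error terms available in the special cases above.

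### 1.4 Method

Chen, Feldman and Hu [CFH] construct Kähler geodesics by solving the homogeneous Monge–Ampère equation on the product of a strip with a Kähler manifold. They cut the strip to a long finite one, and use a harmonic barrier to show that data at the far ends are forgotten exponentially. They then obtain invariance of the solution by comparing it with its translates.

A blow-up of $u$ at an edge point becomes, after adding an explicit function, a solution of the same equation with fibre $\mathbb C^{n-1}$. We apply their truncation and barrier to get a maximum principle for it (Lemma 2). A three-lines argument with displacements along $e^{-Az}\partial_z$ then forces the blow-up to be the explicit model (Section 3). Their Nash–Moser iteration is not needed.

The Paley–Wiener step in Section 5 follows [CW], and the normal-family argument goes back to [AKM]. The approximation step uses a bounded local change of weight in place of the global peak polynomials of [CW].

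## 2. Preliminaries

We use three known results.

**(F1) Bedford–Taylor theory [BT].** On continuous psh functions, $(dd^c\cdot)^n$ is continuous under locally uniform convergence. If $\Psi,V$ are psh on a bounded domain and continuous on its closure, $(dd^cV)^n=0$, and $\Psi\le V$ on the boundary, then $\Psi\le V$.

Functions with locally bounded Laplacian lie in $C^1\cap W^{2,r}_{\rm loc}$ for all $r<\infty$. For psh functions of this kind the Monge–Ampère operator is computed pointwise. The Hessians of two $W^{2,r}_{\rm loc}$ functions agree almost everywhere on the set where the functions agree.

**(F2) Envelopes.** Let $\theta_0$ be a smooth closed form in a big class $\alpha$ on a compact Kähler manifold, and let $f\in C^2$. The largest $\theta_0$-psh function $v\le f$ has locally bounded Laplacian on $\mathrm{Amp}(\alpha)$ [DT]. By balayage and (F1), its Monge–Ampère measure there is
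$$1_{\{v=f\}}(\theta_0+dd^cf)^n,$$
and $\theta_0+dd^cf\ge0$ almost everywhere on $\{v=f\}$. The total mass is $\operatorname{vol}(\alpha)$. The volume is homogeneous of degree $n$ and does not decrease when a pseudoeffective class is added [BEGZ]. The class $\alpha$ contains a Kähler current that is smooth on $\mathrm{Amp}(\alpha)$ [Bo].

**(F3) The Hörmander–Demailly estimate [De].** Let $(X,\omega_X)$ be Kähler and either projective or Stein. Let $\psi$ be a possibly singular weight on a line bundle, with $dd^c\psi\ge b\,\omega_X$ for a continuous $b>0$. Every $\bar\partial$-closed $(n,1)$-form $\gamma$ with values in the bundle equals $\bar\partial\sigma$ for some $\sigma$ with
$$\int|\sigma|^2e^{-\psi}\le C_n\int b^{-1}|\gamma|^2_{\omega_X}e^{-\psi},$$
provided the right side is finite.

### A compact model

In (P), let $\tilde X=\mathbb P^n$, let $E$ be the hyperplane at infinity, and let $\theta_0$ be the Fubini–Study form, with class $\alpha$. Put $F=\varphi-\log(1+|\xi|^2)$.

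In (L), choose a smooth weight $\varphi_0$ on $L$, and a smooth metric on $\mathcal O(E)$ with curvature $\Theta_E$ and canonical section $\sigma_E$. Put
$$\theta_0=\mu^*dd^c\varphi_0-\lambda\Theta_E,\qquad F=\mu^*(\varphi-\varphi_0)-\lambda\log\|\sigma_E\|^2.$$

In both cases $F$ is $C^2$ off $E$ and tends to $+\infty$ at $E$. The relation $\psi-\varphi=v-F$ is a bijection between admissible weights $\psi$ and $\theta_0$-psh functions $v$ on $\tilde X$.

Fix a closed ball $B^0\subset X^\circ$. By compactness of sup-normalized $\theta_0$-psh functions, there is $C_0\ge\sup_{B^0}F$ such that $v\le F$ on $B^0$ implies $v\le C_0$ everywhere. Hence
$$v\le F\text{ on the compact set }\{F\le C_0\}\quad\Longrightarrow\quad v\le\min(F,C_0)\text{ on }\tilde X.\tag{2}$$
Compose $F$ with a smooth cutoff to get $\tilde F\in C^2(\tilde X)$ with $\min(F,C_0+1)\le\tilde F\le F$. By (2), $F$ and $\tilde F$ have the same envelope and the same contact set, namely $D$.

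**Lemma 1.**

(a) *The weight $u$ is admissible. On $X^\circ$ it has locally bounded Laplacian, and $(dd^cu)^n=1_D(dd^c\varphi)^n$.*

(b) *For $s\in H_k$ we have $|s|^2\le Ck^n\|s\|^2e^{ku}$ on $X$.*

(c) *There is an integer $k_0$, and for each coordinate ball $B\Subset X^\circ$ a constant $C$, such that the following holds for large $k$. Let $h:B\to[0,1]$ be continuous with compact support, with $(k-k_0)u+h$ psh. Let $a\in C_c^\infty(B)$ and $\kappa>0$, and suppose that $(k-k_0)u+h-\kappa|\xi|^2$ is psh near $\operatorname{supp}a$. Then some $s\in H_k$ satisfies*
$$\|s-a\|^2\le\frac C\kappa\int_B|\bar\partial a|^2e^{-ku}dm.$$

*Proof.* (a) Apply (F2) to $\tilde F$.

(b) On a ball of radius $k^{-1/2}$ centred in $\{F\le C_0\}$, the weight $k\varphi$ is pluriharmonic up to a uniformly bounded error. The submean inequality gives $|s|^2e^{-k\varphi}\le Ck^n\|s\|^2$ on that set. By (2), the admissible weight $k^{-1}\log\big(|s|^2/(Ck^n\|s\|^2)\big)$ is at most $\varphi$ everywhere. It is therefore at most $u$.

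(c) We first choose a weight $\chi$ on $k_0L-K_X$, locally bounded on $X^\circ$, with $dd^c\chi\ge\omega_X$ for a Kähler form $\omega_X$.

In (P), take $k_0=1$ and $\chi=\log(1+|\xi|^2)$.

In (L), write $E=\sum e_iE_i$. Let $j_i$ be the vanishing order of the Jacobian of $\mu$ along $E_i$, and fix $c\ge j_i+1$ for all $i$. Let $T\in\alpha$ be the Kähler current from (F2), and let $\beta$ be a smooth form in $-\mu^*c_1(K_X)-c[E]$. For large $k_0$ we have $k_0T+\beta\ge\mu^*\omega_X$. The current $k_0T+\beta+(k_0\lambda+c)[E]$ lies in $\mu^*c_1(k_0L-K_X)$. It descends to the curvature of the required weight $\chi$, and
$$\chi\le(k_0\lambda+c)\log|\mathfrak a|^2+O(1).$$

Now put $\psi=(k-k_0)u+h+\chi$, and regard sections of $L^k$ as $(n,0)$-forms with values in $kL-K_X$. Since $u\le\varphi$ and $0\le h\le1$,
$$e^{-k\varphi}dV\le Ce^{-\psi}\ \text{ on }X,\qquad e^{-\psi}\le Ce^{-ku}dm\ \text{ on }B,$$
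with $C$ independent of $k$ and $h$. Also $dd^c\psi\ge b\,\omega_X$ for a continuous $b\ge1$ with $b\ge\kappa/C$ on $\operatorname{supp}a$.

Solve $\bar\partial\sigma=\bar\partial a$ by (F3). Then $s=a-\sigma$ is holomorphic, satisfies the stated estimate, and has $\int|s|^2e^{-\psi}<\infty$. In (P), this finiteness makes $s$ a polynomial of degree $<k$. In (L), it gives
$$\operatorname{ord}_{E_i}\mu^*s+j_i+1>(\lambda k+c)e_i,$$
so $\operatorname{ord}_{E_i}\mu^*s\ge\lambda ke_i$. In both cases $s\in H_k$. ∎

We also need a consequence of the Harnack inequality and the gradient estimate for Poisson's equation. If $g\ge0$ and $|\Delta g|\le M$ on $B(q,4r)$, and $g(q)=0$, then
$$g\le C_nMr^2,\qquad|\nabla g|\le C_nMr\qquad\text{on }\overline{B(q,r)}.\tag{3}$$

## 3. Long strips and a Liouville theorem

For $b>0$ let $S_b=\{(z,w):-1<x<b\}$.

**Lemma 2.** *Let $v_1,v_2$ be bounded and continuous on $\overline{S_b}$. Suppose that $V_i=|w|^2+v_i$ is psh in $S_b$ for $i=1,2$, and that $(dd^cV_2)^n=0$. If $v_1\le v_2$ on $\partial S_b$, then $v_1\le v_2$ on $S_b$.*

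*Proof.* Let $|v_i|\le M$. We use the harmonic barrier of [CFH, Appendix A.3], rescaled to our strip:
$$\beta(z)=\cos\Big(\gamma\Big(x-\frac{b-1}2\Big)\Big)\cosh\gamma y,\qquad\gamma=\frac{\pi}{2(b+1)}.$$
On the strip, $\beta\ge\frac12\cosh\gamma y$. For $0<\varepsilon<1$, the function $\Psi=(1-\varepsilon)V_1-\varepsilon M-\varepsilon\beta$ is psh, and
$$\Psi-V_2\le v_1-v_2-\varepsilon(|w|^2+\beta).$$
Cut the domain to $S_b\cap\{|y|<T,\ |w|<T\}$, where $\varepsilon T^2\ge2M$ and $\varepsilon\cosh\gamma T\ge4M$. The right side is then nonpositive on the whole boundary, including the new ends. By (F1), $\Psi\le V_2$ inside. Let $T\to\infty$ and then $\varepsilon\to0$. ∎

**Theorem 3.** *Let $U$ be psh on $\mathbb C^n$ with bounded Laplacian. Suppose that $U\le|\zeta|^2$, with equality on $\mathbb H$, and that $(dd^cU)^n=0$ on $\{x>0\}$. Then $U=|\zeta|^2-2x_+^2$.*

*Proof.* Put
$$v=U-|\zeta|^2+2x_+^2,\qquad V=|w|^2+v.$$
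Then $v$ is $C^1$ and vanishes on $\mathbb H$. Apply (3) to $|\zeta|^2-U$ at points of $\partial\mathbb H$. This gives $|v|\le Cx_+^2$ and $|\nabla v|\le Cx_+$.

The function $V$ has bounded Laplacian. It equals $|w|^2$ on $\{x<0\}$ and $U+\operatorname{Re}z^2$ on $\{x>0\}$. So its complex Hessian is semipositive with zero determinant almost everywhere. Thus $V$ is psh and $(dd^cV)^n=0$ on all of $\mathbb C^n$.

Fix $b>0$, and let $\Lambda$ be a Lipschitz constant for $v$ on $\{x\le b+1\}$. Let $A>0$, $|c|=1$ and $0<\varepsilon\le e^{-A}$. Define
$$G(z)=z+\varepsilon ce^{-Az},\qquad v_1(z,w)=v(G(z),w)-\Lambda\varepsilon e^{-Ab}.$$
On $\overline{S_b}$ we have $|G(z)-z|\le1$, so $v_1$ is bounded there. Since $G$ is holomorphic, $|w|^2+v_1$ is psh.

We check the two boundary components.

- On $x=-1$, both $(z,w)$ and $(G(z),w)$ lie in $\mathbb H$. Hence $v_1\le0=v$.
- On $x=b$, we have $|G(z)-z|=\varepsilon e^{-Ab}$. Hence $v_1\le v$.

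Lemma 2 with $v_2=v$ gives
$$v(z+\varepsilon ce^{-Az},w)-v(z,w)\le\Lambda\varepsilon e^{-Ab}\qquad\text{on }S_b.$$
Divide by $\varepsilon$, let $\varepsilon\to0$, and maximize over $c$:
$$2|\partial_zv|\le\Lambda e^{-A(b-x)}\qquad\text{on }S_b.$$
The constant $\Lambda$ does not depend on $A$. Letting $A\to\infty$ gives $\partial_zv=0$ on $S_b$. Since $v$ is real, it is independent of $z$ there, and so it vanishes. As $b$ is arbitrary, $v=0$. ∎

## 4. Blow-ups of the envelope

Fix $p\in\Omega$ and adapted coordinates. For $q_j\to p$ and $r_j\to0$, put $D_j=D_{q_j,r_j}$ and
$$\varphi_j(\zeta)=\frac{\varphi(q_j+r_j\zeta)-2\operatorname{Re}P_{q_j}(r_j\zeta)}{r_j^2},\qquad g_j(\zeta)=\frac{(\varphi-u)(q_j+r_j\zeta)}{r_j^2},\qquad U_j=\varphi_j-g_j.$$
Then $\varphi_j\to|\zeta|^2$ in $C^2_{\rm loc}$. By Lemma 1(a), on balls exhausting $\mathbb C^n$ the function $U_j$ is psh, and
$$g_j\ge0,\qquad|\Delta g_j|\le M,\qquad(dd^cU_j)^n=1_{D_j}(dd^c\varphi_j)^n,$$
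with $M$ independent of $j$.

**Lemma 4.** *Suppose that the sets $D_j$ all meet a fixed ball. Along a subsequence, $g_j\to g$ locally uniformly and $D_j\to Z=\{g=0\}$. The function $U=|\zeta|^2-g$ is psh with bounded Laplacian, and*
$$(dd^cU)^n=1_Z(dd^c|\zeta|^2)^n.$$

*Proof.* Estimate (3) and the Arzelà–Ascoli theorem give the limit $g$. Then $|\Delta g|\le M$ and $U$ is psh.

Each compact set disjoint from $Z$ is eventually disjoint from $D_j$. By (F1), $(dd^cU)^n=0$ off $Z$. On $Z$ the Hessian of $g$ vanishes almost everywhere. This proves the formula.

Continuity of the Monge–Ampère operator now gives $1_{D_j}\to1_Z$ weak-* in $L^\infty_{\rm loc}$. Since $|1_{D_j}-1_Z|=1_{D_j}+1_Z-2\cdot1_{D_j}1_Z$, the convergence holds in $L^1_{\rm loc}$. ∎

From now on $\Sigma$ denotes either $\mathbb H$ or $\mathbb C^n$. Put
$$g_\Sigma=2\operatorname{dist}(\cdot,\Sigma)^2,\qquad U_\Sigma=|\zeta|^2-g_\Sigma,\qquad\mathcal K_{\mathbb C^n}(\zeta,\eta)=e^{\langle\zeta,\eta\rangle}.$$
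In both cases $U_\Sigma$ is psh.

**Proposition 5.** *If $D_j\to\Sigma$, then $g_j\to g_\Sigma$ and $U_j\to U_\Sigma$ locally uniformly.*

*Proof.* Lemma 4 applies to a tail of every subsequence, and gives $Z=\Sigma$ up to a null set. Since $Z$ is closed, $Z\supset\Sigma$. If $\Sigma=\mathbb C^n$, then $g=0$. If $\Sigma=\mathbb H$, Theorem 3 gives $g=2x_+^2$. ∎

## 5. The limit kernel

Let $\mathcal F$ be the Fock space of entire functions on $\mathbb C^n$, with $\|f\|_{\mathcal F}^2=\pi^{-n}\int|f|^2e^{-|\zeta|^2}dm$. The next lemma is essentially known; see [CW, M].

**Lemma 6.** *$\mathcal K_\Sigma$ is the reproducing kernel of a closed subspace $\mathcal F_\Sigma\subset\mathcal F$ with two properties.*

(a) *If $f\in\mathcal F$ and $|f|^2\le Ce^{U_\Sigma}$, then $f\in\mathcal F_\Sigma$.*

(b) *The functions $f\in\mathcal F_\Sigma$ with $\int|f|^2e^{-U_\Sigma}dm<\infty$ are dense in $\mathcal F_\Sigma$.*

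*Proof.* For $\Sigma=\mathbb C^n$ take $\mathcal F_\Sigma=\mathcal F$. Now let $\Sigma=\mathbb H$, and let $\mathcal F'$ be the Fock space of $\mathbb C^{n-1}$. The Bargmann transform
$$f(z,w)=(2/\pi)^{1/4}\int_{\mathbb R}a(t,w)e^{-t^2+2tz-z^2/2}dt$$
is unitary from $L^2(\mathbb R;\mathcal F')$ onto $\mathcal F$. Let $\mathcal F_{\mathbb H}$ be the image of the functions supported in $t\le0$. Its kernel is
$$e^{\langle w,w'\rangle}\sqrt{2/\pi}\int_{-\infty}^0e^{-2t^2+2t(z+\bar z')-(z^2+\bar z'^2)/2}dt=\mathcal K_{\mathbb H}(\zeta,\eta).$$
We will use the identity
$$|f|^2e^{-U_{\mathbb H}}=|e^{z^2/2}f|^2e^{-2x_-^2-|w|^2}.\tag{4}$$

(a) Fix $w$. By (4), $\Phi(z)=e^{z^2/2}f(z,w)$ is bounded on $x\ge0$. Its restriction to $x=0$ is a Fourier transform of $a(t,w)e^{-t^2}$, so it lies in $L^2$. The functions $\Phi/(1+\varepsilon z)$ belong to the Hardy space $H^2(x>0)$, and converge to $\Phi$ in $L^2(i\mathbb R)$ as $\varepsilon\downarrow0$. By the Paley–Wiener theorem, $a(t,w)=0$ for almost all $t>0$. Apply this to a countable dense set of $w$.

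(b) By (4) and Plancherel's theorem in $y$,
$$\int|f|^2e^{-U_{\mathbb H}}dm=C\int\|a(t)\|_{\mathcal F'}^2\Big(\int_{\mathbb R}e^{-2t^2+4tx-2x_-^2}dx\Big)dt.$$
For $t<0$, the inner integral is at most $\sqrt{\pi/2}+1/(4|t|)$. So the expression is finite when $a$ is supported in $t\le-\delta$ for some $\delta>0$. Such functions are dense. ∎

The next lemma adds curvature on a large ball at a cost independent of the radius. Here $B_r=B(0,r)$.

**Lemma 7.** *Let $R\ge1$ and $\rho=100R$. There is a continuous function $W$ on $\mathbb C^n$, with $W-\rho^{-2}|\zeta|^2$ psh, such that*
$$W-U_\Sigma\le\frac12-\frac{|\zeta|^2}{\rho^2}\ \text{ on }\overline{B_\rho},\qquad W-U_\Sigma>\frac14\ \text{ on }\overline{B_{2R}}.$$

*Proof.* Put $\varepsilon=\rho^{-2}$, $\delta=2/\rho$ and
$$W=(1-2\varepsilon)\big(|\zeta|^2-g_\Sigma(z+\delta,w)\big)+\varepsilon|\zeta|^2+\tfrac12.$$
The bracket is a translate of $U_\Sigma$ plus an affine function, so it is psh. We have
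$$W-U_\Sigma=\tfrac12-\varepsilon|\zeta|^2+\Gamma,\qquad\Gamma=g_\Sigma(z,w)-(1-2\varepsilon)g_\Sigma(z+\delta,w).$$
If $\Sigma=\mathbb C^n$, then $\Gamma=0$. If $\Sigma=\mathbb H$, use
$$x_+^2+2\delta x_+\le(x+\delta)_+^2\le(x_++\delta)^2.$$
On $\overline{B_\rho}$ this gives $\Gamma\le4x_+\big(\varepsilon x_+-(1-2\varepsilon)\delta\big)\le0$. On $\overline{B_{2R}}$ it gives $\Gamma\ge-4\delta x_+-2\delta^2\ge-1/5$. Finally, $\varepsilon|\zeta|^2\le1/2500$ on $\overline{B_{2R}}$. ∎

**Proposition 8.** *Let $k_j\to\infty$ and $q_j\to p$. If $D_{q_j,k_j^{-1/2}}\to\Sigma$, then $\mathcal K_{k_j,q_j}\to\mathcal K_\Sigma$ locally uniformly.*

*Proof.* Use the notation of Section 4 with $r_j=k_j^{-1/2}$. Write $T_j=T_{k_j,q_j}$ and $\mathcal K_j=\mathcal K_{k_j,q_j}$. By Proposition 5, $U_j\to U_\Sigma$. For any local sections $s,s'$, the substitution $\xi=q_j+r_j\zeta$ gives
$$s\overline{s'}e^{-k_j\varphi}dV=(1+o(1))\,\pi^{-n}\,T_js\,\overline{T_js'}\,e^{-|\zeta|^2}dm(\zeta).\tag{5}$$
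The factor $1+o(1)$ is independent of $s,s'$ and uniform for bounded $\zeta$.

*Step 1: limits lie in $\mathcal F_\Sigma$.* By Lemma 1(b),
$$|T_js|^2\le C\|s\|^2e^{U_j}\qquad(s\in H_{k_j}).\tag{6}$$
So the $\mathcal K_j$ are locally bounded. They are holomorphic in $(\zeta,\bar\eta)$, and hence form a normal family. Pass to a convergent subsequence, fix $\eta$, and put $G=\lim\mathcal K_j(\cdot,\eta)$. It suffices to show that $G=\mathcal K_\Sigma(\cdot,\eta)$.

Let $b_j\in H_{k_j}$ represent the functional $s\mapsto T_js(\eta)$. Then $T_jb_j=\mathcal K_j(\cdot,\eta)$, and $\|b_j\|\le C_\eta$ by (6). By (5), $G\in\mathcal F$. By (6), $|G|^2\le Ce^{U_\Sigma}$. Lemma 6(a) gives $G\in\mathcal F_\Sigma$.

*Step 2: approximation by elements of $H_{k_j}$.* Let $f\in\mathcal F_\Sigma$ satisfy $\int|f|^2e^{-U_\Sigma}dm<\infty$. Put
$$e_R^2=\int_{|\zeta|>R}|f|^2e^{-U_\Sigma}dm,$$
so that $e_R\to0$ as $R\to\infty$. Fix $R>|\eta|+1$ and take $W,\rho$ from Lemma 7.

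In the variable $\zeta$, the weight $(k_j-k_0)u$ equals $\tilde U_j=(1-k_0/k_j)U_j$ plus a pluriharmonic function. For large $j$ we have $|\tilde U_j-U_\Sigma|<1/4$ on $\overline{B_\rho}$. Define $h_j=(W-\tilde U_j)_+$ on $B_\rho$, extended by zero.

By Lemma 7, $h_j$ has compact support in $B_\rho$ and $0\le h_j\le1$. The function $\tilde U_j+h_j$ is psh, since it equals $\max(\tilde U_j,W)$ on $B_\rho$. It equals $W$ near $\overline{B_{2R}}$.

Choose $\chi_R\in C_c^\infty(B_{2R})$ with $0\le\chi_R\le1$, $\chi_R=1$ on $B_R$, and $|\bar\partial\chi_R|\le C/R$. Define $a_j$ by $T_ja_j=\chi_Rf$. Apply Lemma 1(c) on a fixed ball about $p$, with $\kappa=k_j/\rho^2$. For large $j$ it gives $s_j\in H_{k_j}$ with
$$\|s_j-a_j\|^2\le C\,\frac{\rho^2}{k_j}\cdot\frac{k_j}{R^2}\int_{B_{2R}\setminus B_R}|f|^2e^{-U_j}dm\le Ce_R^2.\tag{7}$$
The constant is independent of $R$, because $\rho/R=100$.

*Step 3: $G$ reproduces.* On $B_R$ the function $T_j(s_j-a_j)=T_js_j-f$ is holomorphic. By (5), (7) and the submean inequality on $B(\eta,1)$,
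$$|T_js_j(\eta)-f(\eta)|\le C_\eta e_R.$$
Also $T_js_j(\eta)=\langle s_j,b_j\rangle$, which differs from $\langle a_j,b_j\rangle$ by at most $C_\eta e_R$. By (5),
$$\langle a_j,b_j\rangle\to\pi^{-n}\int\chi_Rf\,\overline G\,e^{-|\zeta|^2}dm.$$
Let $j\to\infty$ and then $R\to\infty$. We obtain $f(\eta)=\langle f,G\rangle_{\mathcal F}$. By Lemma 6(b), this holds for all $f\in\mathcal F_\Sigma$. Since $G\in\mathcal F_\Sigma$, we conclude that $G=\mathcal K_\Sigma(\cdot,\eta)$. ∎

## 6. Proofs of Theorem A and the corollaries

By Lemma 1(b), locally uniformly where $dd^c\varphi>0$,
$$N_k\le Ce^{-k(\varphi-u)}.\tag{8}$$

**Proof of Theorem A.** Statement 1 implies statement 2 by Proposition 8. Statement 2 implies statement 3 by (1).

Assume statement 3. Then $N_k(p)\to1/2$, so $p\in D$ by (8). Let $r_j\to0$ and apply Lemma 4 with centres $p$. Along a subsequence, $g_j\to g$ and $D_{p,r_j}\to Z=\{g=0\}$. It suffices to show that $Z=\mathbb H$ up to a null set.

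For $R\in\mathbb N$ put $k_j(R)=\lceil R^2/r_j^2\rceil$. By statement 3,
$$N_{k_j(R)}(p+r_j\zeta)\to\tfrac12\operatorname{erfc}(\sqrt2Rx)\qquad(j\to\infty).\tag{9}$$
By (8), this limit is at most $Ce^{-R^2g(\zeta)}$. If $x\le0$, the limit is at least $1/2$, and letting $R\to\infty$ gives $g(\zeta)=0$. Thus $Z\supset\mathbb H$.

Suppose that $Z\setminus\mathbb H$ has positive measure. Choose a density point $\zeta^0$ of $Z$ outside $\mathbb H$, and put $q_j=p+r_j\zeta^0$. For fixed $R$,
$$D_{q_j,k_j(R)^{-1/2}}\to R(Z-\zeta^0)\qquad(j\to\infty).$$
As $R\to\infty$, the sets $R(Z-\zeta^0)$ tend to $\mathbb C^n$, and the limit in (9) at $\zeta^0$ tends to $0$.

Choose $j=j(R)$ large enough, and put $k=k_j(R)$ and $q=q_j$. As $R\to\infty$, we then have $k\to\infty$, $q\to p$, $D_{q,k^{-1/2}}\to\mathbb C^n$ and $N_k(q)\to0$. But Proposition 8 and (1) give $N_k(q)\to1$. This is a contradiction. ∎

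**Proof of Corollary C.** By Lemma 1(a), $S$ and $D$ differ by a null set in $\Omega$. The coordinates $H^{1/2}(\xi-p)$ are adapted. In them $J=1/\det H$, and the tangent half-space of $S$ has outer unit normal $\nu$. Rotate $\nu$ to $e_1=(1,0,\dots,0)$ and apply Theorem A. The unimodular factors come from $\operatorname{Im}P_p$. ∎

**Proof of Corollary D.** For small $\lambda$ the class $\alpha$ on the blow-up of $Y$ is Kähler, so $D\subset X\setminus Y=\Omega$. Ross and Witt Nyström [RW, §1.5] proved that $D$ is smoothly bounded for small $\lambda$.

By compactness, it suffices to consider $k_j\to\infty$ and $q_j\to p$ with $t_j=\sqrt{k_j}\,d(q_j)\to t\in[-\infty,\infty]$, and to show that $N_{k_j}(q_j)\to\frac12\operatorname{erfc}(\sqrt2t)$.

If $p\notin D$, then $t=+\infty$ and $\varphi-u\ge c>0$ near $p$, so (8) applies. If $t=-\infty$, apply Proposition 8 with $\Sigma=\mathbb C^n$.

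In the remaining cases $p\in\partial D$. Choose adapted coordinates in which the outer normal at $p$ is $e_1$. Let $p_j\in\partial D$ be nearest to $q_j$. Then
$$q_j-p_j=d(q_j)(e_1+o(1)),$$
and $D_{p_j,r_j}\to\mathbb H$ for every sequence $r_j\to0$.

If $t$ is finite, apply Proposition 8 with centres $p_j$, together with (1). If $t=+\infty$, apply Proposition 5 with centres $p_j$ and $r_j=d(q_j)$. It gives $k_j(\varphi-u)(q_j)=(2+o(1))t_j^2\to\infty$, and (8) finishes the proof. ∎

## 7. Proof of Theorem B

For the classical obstacle problem, finiteness of the perimeter goes back to Brezis and Kinderlehrer [BK]. Here we show that small translates of $D$ lie in the contact set of a slightly larger class, and then compare volumes.

Work on $\tilde X$ with a Kähler form $\omega$, and put $\theta=\theta_0+dd^c\tilde F$. For $0\le t\le1$, let $v_t$ be the largest $(\theta_0+t\omega)$-psh function below $\tilde F$. Put $D^t=\{v_t=\tilde F\}$. Then $D=D^0\subset D^t$.

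*Step 1: the contact set grows at most linearly.* Since $\alpha$ is big, $C\alpha-[\omega]$ is pseudoeffective for some $C$. Hence
$$\operatorname{vol}(\alpha+t[\omega])\le(1+Ct)^n\operatorname{vol}(\alpha).$$
By (F2), $\theta\ge0$ almost everywhere on $D$, and $\theta+t\omega\ge0$ almost everywhere on $D^t$. Therefore
$$\int_{D^t\setminus D}(\theta+t\omega)^n\le\operatorname{vol}(\alpha+t[\omega])-\operatorname{vol}(\alpha)\le C't,\tag{10}$$
and the integrand is nonnegative almost everywhere.

Fix $p\in D\cap\Omega$. Choose coordinates centred at $p$, scaled so that $B_4\Subset\Omega$ and $\tilde F=F$ on $B_4$. There $\theta=dd^c\varphi$ is Lipschitz and uniformly positive. So (10) gives
$$m\big((D^t\setminus D)\cap B_4\big)\le Ct.\tag{11}$$

*Step 2: translates of $D$ lie in $D^t$.* Put $V=v_0-\tilde F\le0$. By Lemma 1(a), $V$ has a Lipschitz constant $\Lambda>0$ on $B_4$. Choose $\chi\in C_c^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_2$. For small nonzero $h\in\mathbb C^n$, define on $B_3$
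$$V_h(\xi)=V(\xi-h)-2\Lambda|h|(1-\chi(\xi)).$$
Then $V_h\le0$, and $V_h<V$ near $\partial B_3$. Since $\theta+dd^cV\ge0$,
$$\theta+dd^cV_h\ge\theta-\theta(\cdot-h)+2\Lambda|h|\,dd^c\chi\ge-C_1|h|\,\omega.$$
Let $\hat V$ equal $\max(V,V_h)$ on $B_3$ and $V$ elsewhere. With $t=C_1|h|$, the function $\tilde F+\hat V$ is $(\theta_0+t\omega)$-psh and at most $\tilde F$. It is therefore at most $v_t$. Since $\hat V=0$ on $(D+h)\cap B_2$, this set lies in $D^t$.

*Step 3: conclusion.* By (11),
$$m\big(((D+h)\setminus D)\cap B_2\big)\le C|h|.$$
Apply this to $-h$ as well, and translate. We obtain
$$\|1_D(\cdot-h)-1_D\|_{L^1(B_1)}\le C|h|$$
for all small $h$. Thus $1_D$ has bounded variation near $p$. It vanishes near points outside $D$, so $D$ has locally finite perimeter in $\Omega$.

By De Giorgi's theorem, such a set has a tangent half-space at every point of its reduced boundary. By Federer's theorem, $\mathcal H^{2n-1}$-almost every point at which it has neither density $0$ nor density $1$ belongs to the reduced boundary [AFP, Theorems 3.59 and 3.61]. Theorem A applies at all these points. ∎
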